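# Hadwiger's theorem without continuity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the upper semicontinuous, rigid motion invariant valuations on convex bodies in every dimension. Apart from the volume, they are exactly the integrals over the normal bundle of quasiconcave functions of the generalized principal curvatures. We also prove that every locally bounded, rigid motion invariant valuation on polytopes is a linear combination of the intrinsic volumes.

## 1. Introduction

Let $\mathcal K^n$, $n\ge2$, be the space of nonempty compact convex subsets of $\mathbb R^n$ with the Hausdorff metric. A *valuation* is a real function with $\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)$ whenever $K\cup L$ is convex. We put $\mu(\emptyset)=0$. A *motion* is a proper rigid motion, and *invariant* means invariant under motions.

By Hadwiger's theorem [Ha], the continuous invariant valuations are the linear combinations of the intrinsic volumes $V_0,\dots,V_n$. Hug and Schneider [HS] proved a local, tensor-valued version. Continuity excludes basic valuations such as affine surface area. As recalled in [HS], Blaschke and Hadwiger themselves wanted a classification under a weaker hypothesis, local boundedness. The best previous results without continuity are the following.

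* Ludwig and Reitzner [LR] showed that the upper semicontinuous valuations invariant under translations and $\mathrm{SL}(n)$ are $c_0V_0+c_1V_n+c_2\Omega$, where $\Omega$ is affine surface area and $c_2\ge0$.
* Ludwig [L1] classified the upper semicontinuous invariant valuations for $n=2$. They are combinations of intrinsic volumes and boundary integrals of concave functions of the curvature. See [Ba] for functions of one variable. For $n\ge3$ there are families of examples [L2], but to my knowledge no classification.
* Knoerr [Kn] proved Hadwiger's theorem for measurable valuations on polytopes. He records that the locally bounded case of this question [MS, Problem 15.4] remains open.

We solve the semicontinuous problem and the locally bounded problem in all dimensions.

Put $m=n-1$ and $\Sigma=\mathbb R^n\times S^{n-1}$, and let $B$ be the unit ball. The normal bundle $N(K)\subset\Sigma$ consists of the pairs $(x,u)$ with $u$ an outer unit normal of $K$ at $x$. The map $(x,u)\mapsto x+u$ is bi-Lipschitz from $N(K)$ onto the $C^{1,1}$ hypersurface $\partial(K+B)$. Surface area on this hypersurface therefore defines a measure $\sigma_K$ on $N(K)$.

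At almost every $z\in N(K)$ the hypersurface has a shape operator $A_K(z)$, with ordered eigenvalues $a_K(z)\in[0,1]^m$. In terms of the generalized curvatures $k_i\in[0,\infty]$ of [HS, §4], these are $a_i=k_i/(1+k_i)$. For a bounded symmetric Borel function $F$ on $[0,1]^m$ put
$$\Phi_F(K,\eta)=\int_{\eta\cap N(K)}F(a_K)\,d\sigma_K,\qquad \Phi_F(K)=\Phi_F(K,\Sigma).$$
Through the eigenvalues, we also regard $F$ as a function of symmetric matrices $0\le A\le I$. Let $\mathcal Q$ be the set of continuous symmetric $F$ that are *quasiconcave* in the sense of Morrey and Meyers [Me]:
$$\int_{(0,1)^m}F(A+D^2\varphi)\le F(A)\quad\text{whenever }\varphi\in C_c^\infty((0,1)^m),\ 0<A+D^2\varphi<I. \tag{1.1}$$

**Theorem A.** *A function $\mu:\mathcal K^n\to\mathbb R$ is an upper semicontinuous invariant valuation if and only if*
$$\mu=cV_n+\Phi_F\qquad\text{with }c\in\mathbb R,\ F\in\mathcal Q.$$
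*The pair $(c,F)$ is unique.*

**Theorem B.** *An invariant valuation on polytopes that is bounded on the polytopes in each ball is a linear combination of $V_0,\dots,V_n$.*

We also obtain a local theorem in the framework of [HS].

**Theorem C.** *Let $\Gamma(K,\cdot)$, $K\in\mathcal K^n$, be finite signed Borel measures on $\Sigma$. Then $\Gamma=\Phi_F(\cdot,\cdot)$ for some $F\in\mathcal Q$ if and only if:*

1. *$\Gamma(gK,g\eta)=\Gamma(K,\eta)$ for all isometries $g$;*
2. *$\Gamma(K,\eta)=\Gamma(L,\eta)$ whenever $\eta\cap N(K)=\eta\cap N(L)$;*
3. *$K\mapsto\int f\,d\Gamma(K,\cdot)$ is upper semicontinuous for all bounded continuous $f\ge0$.*

The normal bundle is indispensable. The function $F(A)=\operatorname{tr}(A-A^2)$ is concave, so it lies in $\mathcal Q$. The valuation $\Phi_F$ vanishes on polytopes, but for $n\ge3$ it is positive on $(n-1)$-dimensional balls. Hence it is not a combination of intrinsic volumes and integrals $\int_{\partial K}\zeta(k_1,\dots,k_m)$, and the literal extension of the planar theorem is false.

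The main difficulty in Theorem A is that $\mu$ need not vanish on lower-dimensional sets, so dissecting $K$ creates uncontrolled boundary terms. We instead split $K$ simultaneously in the point and the normal (Section 4). We then graft many copies of one piece onto another body.

Comparison by replication is inspired by [LR, L1], and the lattice arrangement by [HS, §5]. The averaging in Section 2 adapts a spherical argument of Wang and Wu [WW] and Lotz [Lo].

Below, a *body* is an element of $\mathcal K^n$ with interior points. It is *smooth* if its boundary is $C^\infty$ with positive curvature. The support function of $K$ is $h_K$. Positive constants $c,C$ may change from line to line.

## 2. Polytopes

We use the following classical facts.

* A valuation on polytopes extends to a linear functional on the span of their indicator functions [S, §6.2].
* If it is translation invariant, its value at $kP$ is a polynomial in $k\in\mathbb N_0$. If it is also homogeneous of degree one, it is Minkowski additive [S, §6.3].
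* Every simplex can be dissected into mirror-symmetric polytopes [KR, §8.3].
* Modulo lower-dimensional sets, every polytope is a signed sum of orthoschemes. For an orthoscheme $S$, the set $(s+t)S$ dissects into translates of $sS$, $tS$ and orthogonal products of lower-dimensional simplices [Ha, Ch].

**Proposition 2.1.** *Let $\mu$ be an invariant valuation on polytopes, bounded above on the polytopes in each ball. Assume that it is either (i) Borel measurable or (ii) also bounded below on the polytopes in each ball. Then $\mu$ is a linear combination of intrinsic volumes.*

Case (ii) is Theorem B. Case (i), which we need for Theorem A, also follows from [Kn].

*Proof.* We use induction on $n$. The case $n=1$ holds because an additive function on $(0,\infty)$ that is bounded above on an interval is linear.

**Step 1: reduction.** Subtracting intrinsic volumes, we may assume that $\mu$ is *simple* (zero on lower-dimensional polytopes) and vanishes on the unit cube. Then $\mu$ is also reflection invariant. We must show $\mu=0$.

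By induction applied to each factor, $\mu$ is a multiple of volume on the products $P\times Q$ belonging to a fixed nontrivial orthogonal decomposition. So it vanishes on them. Hence $t\mapsto\mu(tS)$ is additive, and thus linear, for orthoschemes $S$. Therefore $\mu$ is homogeneous of degree one.

The complement of a simplex in a cube dissects into at most $n+1$ polytopes. The upper bound therefore gives a lower bound on simplices, and
$$|\mu(S)|\le C\operatorname{diam}S\quad\text{for all simplices }S. \tag{2.1}$$

**Step 2: in case (ii), $\mu$ is continuous on $n$-simplices.** Now (2.1) holds for all polytopes. Let $\mathcal L$ be the space of functions $h_P-h_Q$ with $P,Q$ polytopes. It is a dense vector sublattice of $C(S^{n-1})$. The formula $\mu(h_P-h_Q)=\mu(P)-\mu(Q)$ defines a rotation invariant linear functional on it.

For open $U\subset S^{n-1}$, let $[f]_U$ be the infimum of all $\lambda$ such that $f=h_P-h_Q$ on $U$ with polytopes $P,Q\subset\lambda B$. This is a seminorm. Since
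$$\max(h_P-h_Q,h_{P'}-h_{Q'})=\max(h_{P+Q'},h_{P'+Q})-h_{Q+Q'},$$
we have $[\max(f,g)]_U\le[f]_U+[g]_U$. For $\chi\ge0$, the truncation $\tau(f,\chi)=\max(\min(f,\chi),-\chi)$ therefore satisfies
$$[\tau(f,\chi)]_U\le[f]_U+2[\chi]_U. \tag{2.2}$$

Let $U(u,r)$ be the open cap $\{v:|v-u|<r\}$, where $r\le1$. We claim
$$\operatorname{supp}f\subset U(u,r)\quad\Longrightarrow\quad|\mu(f)|\le Cr^{n-2}[f]_{U(u,r)}. \tag{2.3}$$
By scaling, suppose $f=h_P-h_Q$ on the cap with $P,Q\subset B$. The function $f+h_Q$ is locally convex away from $0$, hence convex. Redefining $P$, we may assume $f=h_P-h_Q$ everywhere, still with $P\subset B$. In particular $|f|\le2r$.

Choose $N\ge cr^{1-n}$ unit vectors $v_i$ with mutual distances at least $3r$, and rotations with $\vartheta_iu=v_i$. Put
$$P_i=\vartheta_iP+4v_i/r,\qquad Q_i=\vartheta_iQ+4v_i/r.$$
Let $v\in U(v_i,r)$, $j\ne i$ and $d=|v-v_j|\ge2r$. Both $h_{P_i}(v)$ and $h_{Q_i}(v)$ exceed both $h_{P_j}(v)$ and $h_{Q_j}(v)$ by at least
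$$\tfrac2r(d^2-r^2)-d-3r>0.$$
Thus $\max_ih_{P_i}-\max_ih_{Q_i}=\sum_i\vartheta_if$. Both maxima are support functions of polytopes in $(5/r)B$. So $N|\mu(f)|\le C/r$, which proves (2.3).

Next, suppose $f_j\in\mathcal L$ and $\delta_j=\sup|f_j|\to0$. If the caps $U(u_i,r/2)$ form a finite cover of the sphere, then
$$\limsup_j|\mu(f_j)|\le Cr^{n-2}\sum_i\limsup_j\,[f_j]_{U(u_i,r)}. \tag{2.4}$$
Indeed, choose $0\le\chi_i\in\mathcal L$ supported in $U(u_i,r)$, with $\chi_i\ge1$ on $U(u_i,r/2)$. Then $f_j$ is the sum over $i$ of
$$\tau\big(f_j,\delta_j(\chi_1+\dots+\chi_i)\big)-\tau\big(f_j,\delta_j(\chi_1+\dots+\chi_{i-1})\big).$$
The $i$th term is supported in $U(u_i,r)$. Apply (2.2) and (2.3).

Now let $n$-simplices $S_j$ converge to an $n$-simplex $S$, and put $f_j=h_{S_j}-h_S$. For an edge $e$ of $S$, call its set $N_e$ of outer unit normals a *wall*. Fix $\eta>0$ and $J\in\mathbb N$. Remove from $N_e$ the open $\eta$-neighbourhood of its relative boundary, obtaining pairwise disjoint compact sets $N_e'$.

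Choose $0\le\chi_e\in\mathcal L$ with disjoint supports and $\chi_e>1$ on $N_e'$. Put $f_{j,e}=\tau(f_j,\delta_j\chi_e)$. Choose rotations $\vartheta_{j,e}\to\mathrm{id}$ that make $e$ parallel to the corresponding edge $e_j$ of $S_j$. Set
$$g_j=f_j+\sum_e\Big(\frac1J\sum_{k=0}^{J-1}\vartheta_{j,e}^kf_{j,e}-f_{j,e}\Big).$$
Then $\mu(g_j)=\mu(f_j)$ and $g_j\to0$ uniformly. For caps $U$ of sufficiently small radius, $\limsup_j[g_j]_U$ has the following bounds.

* It is always at most a constant independent of $\eta$ and $J$, by (2.2).
* It is $0$ if $\overline U$ misses all walls. Near $\overline U$, the $f_j$ are then eventually linear and tend to zero.
* It is at most $C/J$ if $\overline U$ meets $N'_e$. Near $\overline U$ we then have $f_{j,e}=f_j=h_{e_j}-h_e$, and the other truncations vanish. The seminorm of $h_{e_j}-\vartheta_{j,e}h_e$ tends to zero. Up to this error, the average telescopes to $(\vartheta_{j,e}^Jh_e-h_e)/J$.

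Apply (2.4) to $g_j$, with $r<\eta$ small and $\{u_i\}$ a maximal $r/2$-separated set. At most $Cr^{2-n}$ closed caps meet a wall, and at most $C\eta r^{2-n}$ meet some $N_e\setminus N_e'$. Hence $\limsup|\mu(S_j)-\mu(S)|\le C(\eta+1/J)$. This proves continuity.

**Step 3: averaging.** For a polytope $T\subset e_n^\perp$ put
$$c(y,T)=-\operatorname{sgn}(y_n)\,\mu(\operatorname{conv}(\{y\}\cup T)).$$
In both cases this is measurable in $y$, and it is odd in $y_n$. Let $\rho$ be a smooth, compactly supported, radial probability density. Put $\rho_R(y)=R^{-n}\rho(y/R)$.

For an $n$-simplex $S$, the value $\mu(S)$ is the signed sum of the values on the pyramids with apex $y$ over the facets. Average this identity against $\rho_R$. After a rotation, a given facet is $T+he_n$, with outer normal $e_n$. By oddness, (2.1) and Taylor's formula, its contribution is
$$\int\rho_R(y+he_n)c(y,T)\,dy=h\gamma_R(T)+O(1/R),\qquad \gamma_R(T)=\int\partial_n\rho_R(y)\,c(y,T)\,dy.$$
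Similarly, $\gamma_R(T+t)-\gamma_R(T)=O(1/R)$ for $t\in e_n^\perp$. Also $\limsup_R|\gamma_R(T)|\le C$, with one constant for all simplices $T$.

The limit $\gamma$ of $\gamma_R$ along a free ultrafilter on $\mathbb N$ is therefore a simple translation invariant valuation in $e_n^\perp$, bounded on all simplices. The polynomial $k\mapsto\gamma(kT)$ is bounded and vanishes at $0$. Hence $\gamma=0$ and $\mu(S)=0$. ∎

## 3. Curvature integrals

Write $x=(x',x_n)$. A *frame* at $z\in\Sigma$ is a motion $g$ taking $(0,e_n)$ to $z$. For $z\in N(K)$ and $(x,u)\in g^{-1}N(K)$ near $(0,e_n)$, put $w=x'+u'$. Its length is comparable to the distance from $(x,u)$ to $(0,e_n)$.

Suppose $A_K(z)$ exists and has matrix $A$ in this frame. With $q_A(w)=\frac12\langle Aw,(I-A)w\rangle$, we have
$$x'=(I-A)w+o(|w|),\qquad u'=Aw+o(|w|),\qquad x_n=-q_A(w)+o(|w|^2). \tag{3.1}$$
The last formula follows from $x_n+u_n=1-\frac12\langle Aw,w\rangle+o(|w|^2)$ and $u_n=1-\frac12|Aw|^2+o(|w|^2)$.

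On $N(K)\cap N(L)$ the measures $\sigma_K,\sigma_L$ agree, and $A_K=A_L$ almost everywhere. So $\Phi_F$ satisfies conditions 1 and 2 of Theorem C.

By additivity of the index function [S, p. 231], $\sum c_i\mathbf 1_{K_i}=0$ implies $\sum c_i\mathbf 1_{N(K_i)}=0$. If $\Gamma$ satisfies condition 2 and $\Gamma(K,\cdot)$ is concentrated on $N(K)$, it follows that
$$\textstyle\sum c_i\mathbf 1_{K_i}=0\quad\Longrightarrow\quad\sum c_i\Gamma(K_i,\cdot)=0. \tag{3.2}$$
One checks this on each atom of the partition generated by the $N(K_i)$. In particular, $\Phi_F$ is a valuation.

The area element of $\partial(K+tB)$ is $\prod(1-a_i+ta_i)\,d\sigma_K$. By the local Steiner formula, the symmetric multi-affine $F$ give exactly the linear combinations of the support measures. Their total masses are the combinations of $V_0,\dots,V_{n-1}$.

A smooth body with all principal curvatures in $(0,1)$ equals $K+B$ with $K$ smooth, as one sees by subtracting $1$ from its support function.

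**Lemma 3.1.** *For $K\in\mathcal K^n$ there are smooth $K_j\to K$ with $\Phi_F(K_j)\to\Phi_F(K)$ for all continuous $F$.*

*Proof.* Take $0\in K$, and let $g$ be the gauge of $K+B$. It is locally $C^{1,1}$ away from $0$. With smooth approximate identities $\rho_j\ge0$ on $\mathrm{SO}(n)$, put
$$g_j(x)=\int g(\vartheta x)\rho_j(\vartheta)\,d\vartheta+|x|/j.$$
These are gauges of smooth bodies. On the sphere, $g_j\to g$ in $C^1$, and the Hessians converge boundedly and in $L^1$.

The shape operator of a level set is $D^2g/|\nabla g|$ restricted to $\nabla g^\perp$. So the shape operators converge in measure. Their eigenvalues are at most $1+o(1)$, because this expression is linear in $D^2g$ with continuous coefficients. After dilation by factors $1+o(1)$, the bodies have the form $K_j+B$. ∎

**Lemma 3.2.** *Let $F$ be continuous and symmetric. If $K\mapsto\Phi_F(K)$ is upper semicontinuous, then $F\in\mathcal Q$. If $F\in\mathcal Q$, then $\Phi_F$ satisfies condition 3 of Theorem C.*

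*Proof.* Put $Q=(0,1)^m$. Given $A,\varphi$ as in (1.1), extend $\varphi$ periodically. Choose an ellipsoid $K$ such that $\partial(K+B)$ is locally the graph of a convex $f$ with $Df(0)=0$ and $D^2f(0)=A$. On $sQ$, replace $f$ by $f+(s/j)^2\varphi(j\,\cdot/s)$.

For small $s$, this gives bodies $K_j+B$ with $K_j\to K$. As $s\to0$, uniformly in $j$,
$$\Phi_F(K_j)-\Phi_F(K)=s^m\Big(\int_QF(A+D^2\varphi)-F(A)+o(1)\Big).$$
Upper semicontinuity gives (1.1).

For the converse we use the blow-up method [FM]. Let $K_j\to K$, and transport $\Phi_F(K_j,\cdot)$ to $\partial(K_j+B)$. Any weak subsequential limit has a bounded density $h$ on $\partial(K+B)$. The metric projections onto $K_j$ converge locally uniformly, so it suffices to prove $h\le F(A_K)$ almost everywhere.

Fix a Lebesgue point $p$ of $h$ where $A=A_K$ exists. Write the hypersurfaces near $p$ as graphs of convex functions $f_j$ over the tangent plane at $p$. Extend $F$ continuously and symmetrically beyond the cube. A diagonal choice of $s_i\to0$ and $j_i\to\infty$ gives functions $v_i(y)=s_i^{-2}f_{j_i}(s_iy)$ with
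$$v_i\to\tfrac12\langle Ay,y\rangle\text{ in }C^1(\overline Q),\qquad0\le D^2v_i\le(1+o(1))I,\qquad\int_QF(D^2v_i)\to h(p).$$
For small $\delta>0$, put $\tilde v_i=(1-2\delta)v_i+\delta|y|^2/2$ and $\tilde A=(1-2\delta)A+\delta I$. Take $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$, and set $\varphi_i=\chi\,(\tilde v_i-\frac12\langle\tilde Ay,y\rangle)$. Then, uniformly,
$$\tilde A+D^2\varphi_i=\chi D^2\tilde v_i+(1-\chi)\tilde A+o(1).$$
The eigenvalues eventually lie in $[\delta/2,1-\delta/2]$, so (1.1) applies to $\varphi_i$ by mollification. Thus
$$\limsup_i\int_QF(D^2\tilde v_i)\le F(\tilde A)+C\,|\{y\in Q:\chi(y)\ne1\}|.$$
Let the last measure tend to zero, and then let $\delta\to0$. This gives $h(p)\le F(A)$. ∎

This proves the "if" part of Theorem A.

For uniqueness, apply (1.1) to $\chi(y)j^{-2}\psi(jy_i)$ with $\psi$ smooth and periodic. Letting $j\to\infty$ and $\chi\uparrow1$ shows that every $F\in\mathcal Q$ is concave in each variable.

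If $cV_n+\Phi_F=0$ with $F$ continuous, then $\pm F\in\mathcal Q$ by Lemma 3.2. So $F$ is multi-affine. Linear independence of the intrinsic volumes gives $c=0$ and $F=0$.

## 4. Splitting and grafting

For a body $L$, define the following compact sets.

* $S(L)\subset\partial L$ is the set of points near which $L$ does not coincide with a polyhedron.
* $S^*(L)\subset S^{n-1}$ is the set of directions near which $h_L$ is not a maximum of finitely many linear functions.
* $Z(L)=\{(x,u)\in N(L):x\in S(L)\text{ or }u\in S^*(L)\}$.

By compactness, $L$ is a polytope if $S(L)=\emptyset$. We need three facts.

**(F1)** If $0\in\operatorname{int}L$, the map $(x,u)\mapsto(u/h_L(u),x/|x|)$ takes $Z(L)$ onto $Z(L^\circ)$. This holds because $h_L$ is the gauge of the polar body $L^\circ$.

**(F2)** If $(x,u)\in Z(L)$, the face of $L$ with normal $u$ meets $S(L)$. Otherwise $x\notin S(L)$, and a thin cap of $L$ in direction $u$ is a polytope. Its support function equals $h_L$ near $u$, so also $u\notin S^*(L)$.

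**(F3)** If $y\in S(L)$ lies strictly between $x,\tilde x\in L$, then $[x,y]\subset S(L)$. Otherwise, near some $p\in(x,y)$, the body $L$ agrees with its polyhedral support cone $C\supset L$ at $p$. The homothety with centre $\tilde x$ taking $p$ to $y$ maps $L$ into $L$ and $C$ onto $C$. So $L$ agrees with $C$ near $y$, a contradiction.

Let $\nu$ be any valuation on $\mathcal K^n$ that vanishes on polytopes. The valuation $P\mapsto\nu(L\cap P)$ extends to a linear functional $\lambda_L$ on the span of indicators of polytopes. Then
$$\lambda_L(f)=0\quad\text{if }f=0\text{ near }S(L). \tag{4.1}$$
Indeed, cover the support of $f$ by finitely many cubes missing $S(L)$. Inclusion–exclusion writes $f$ as a combination of indicators of polytopes $P$ missing $S(L)$. For these, $L\cap P$ is a polytope or empty.

**Lemma 4.1 (splitting).** *Assume also $\nu\ge0$. Let $Z(L)\subset(X_1\cup X_2)\times V$, where $X_1,X_2$ are nonempty open convex sets and $V\subset S^{n-1}$ is open. There are bodies $L_1,L_2$, arbitrarily close to $L$, with*
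$$Z(L_i)\subset X_i\times V,\qquad\nu(L)\le\nu(L_1)+\nu(L_2).$$

*Proof.* Cover $S(L)$ by nonempty compact convex sets $C_i\subset X_i$. For suitable $0<s\ll t\ll1$, the strictly convex function
$$\psi_i(x)=\operatorname{dist}(x,C_i)+s|x|^2-t$$
is negative on $C_i$, and $\{\psi_i\le0\}$ is a compact subset of $X_i$.

Let $g$ be the gauge of $L$ about an interior point. The bodies $Q_i=\{g+\varepsilon\psi_i\le1\}$ are strictly convex and tend to $L$ as $\varepsilon\to0$. They satisfy
$$S(L)\cap C_i\subset\operatorname{int}Q_i,\qquad\partial L\cap Q_i\subset\{\psi_i\le0\}.$$
Choose polytopes $P_i\supset Q_i$ very close to $Q_i$. By strict convexity, their proper faces have arbitrarily small diameter. So we may assume that $X_i$ contains $\partial L\cap P_i$ and every proper face of $P_i$ that meets $\partial L$.

Put $L_i=L\cap P_i$. Near $S(L)$ we have $\mathbf 1_{P_1}+\mathbf 1_{P_2}-\mathbf 1_{P_1\cap P_2}=1$. By (4.1),
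$$\nu(L)=\nu(L_1)+\nu(L_2)-\nu(L_1\cap L_2)\le\nu(L_1)+\nu(L_2).$$

Let $(x,u)\in Z(L_i)$. By (F2), $(y,u)\in N(L_i)$ for some $y\in S(L_i)\subset S(L)$. As $L_i\to L$, all limits of such pairs $(y,u)$ lie in $Z(L)$. Hence $u\in V$ if $L_i$ is close enough to $L$.

If $x\in\partial L$, then $x\in X_i$. If $x\in\operatorname{int}L$, then $u$ is a normal of $P_i$ at $x$. The corresponding face of $P_i$ contains $y\in\partial L$, so again $x\in X_i$. ∎

**Lemma 4.2 (grafting).** *Let $L_1,\dots,L_N$ be bodies, $S=\bigcup S(L_i)$ and $K_0\in\mathcal K^n$. Suppose that*
$$\langle y-x,u\rangle<0\quad\text{for all }i,\ (x,u)\in Z(L_i),\ y\in K_0\cup\bigcup_{j\ne i}S(L_j).$$
*Then there are bodies $M$, arbitrarily close to $\operatorname{conv}(K_0\cup S)$, with $\nu(M)=\sum\nu(L_i)$.*

*Proof.* Discard the $L_i$ that are polytopes. Let $\tilde L_i$ be the intersection of the supporting halfspaces of $L_i$ at points within distance $\delta$ of $S(L_i)$. It agrees with $L_i$ near $S(L_i)$. For small $\delta$, its interior contains $K_0$ and all other $S(L_j)$.

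Let $M_0$ be the intersection of all $\tilde L_i$ with a large cube. It agrees with $L_i$ near $S(L_i)$, and $K_0\subset\operatorname{int}M_0$. So $S$ is open and closed in $S(M_0)$.

The compact set $S(M_0)\setminus S$ misses $\operatorname{conv}(K_0\cup S)$. Indeed, a common point $y$ lies on $\partial M_0$, hence in $\operatorname{conv}S$. By (F3), a segment in $S(M_0)$ joins $y$ to $S$, which is impossible.

Choose a polytope $P$ that is a small neighbourhood of $\operatorname{conv}(K_0\cup S)$, and put $M=M_0\cap P$. Then $S(M)=S$. The sets $S(L_i)$ are disjoint. Choose disjoint neighbourhoods $R_i$ of them, each a finite union of cubes, on which $M$ and $L_i$ agree. By (4.1),
$$\nu(M)=\sum\lambda_M(\mathbf 1_{R_i})=\sum\lambda_{L_i}(\mathbf 1_{R_i})=\sum\nu(L_i).\qquad∎$$

## 5. The representation

Let $\mu$ be an upper semicontinuous invariant valuation. It is Borel, and it is bounded above on compact subsets of $\mathcal K^n$. By Proposition 2.1(i), we may subtract intrinsic volumes and assume that **$\mu$ vanishes on polytopes**. Approximation by polytopes then gives $\mu\ge0$.

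### 5.1. The integrand

**Lemma 5.1.** *If $\operatorname{diam}Z(L)\le r$ with $0<r\le1$, then $\mu(L)\le Cr^m$.*

*Proof.* We may assume $Z(L)\neq\emptyset$. Take $N\ge cr^{-m}$ unit vectors $v_i$ with mutual distances at least $5r$. Take copies $L_i$ of $L$ under motions, with $(v_i,v_i)\in Z(L_i)$.

Let $(x,u)\in Z(L_i)$, $y\in S(L_j)$ with $j\ne i$, and $d=|v_i-v_j|$. Using $\langle x-v_i,u\rangle\ge0$ and $\langle y-v_j,v_j\rangle\le0$, we get
$$\langle y-x,u\rangle\le\langle y-v_j,u-v_j\rangle+\langle v_j-v_i,u\rangle\le r(r+d)-\tfrac12d^2+rd<0.$$
Also $\langle x,u\rangle\ge\langle v_i,u\rangle>0$. Grafting with $K_0=\{0\}$ gives $M\subset3B$ with $N\mu(L)=\mu(M)\le C$. ∎

For $a\in[0,1]^m$ put $A=\operatorname{diag}(a)$. Let $T(a,\varepsilon,r)$ be the open set of $(x,u)\in\Sigma$ with $u_n>0$ such that, for some $w\in[-r,r]^m$,
$$|x'-(I-A)w|<\varepsilon r,\qquad|u'-Aw|<\varepsilon r,\qquad|x_n+q_A(w)|<\varepsilon r^2.$$
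Define
$$F_\varepsilon(a)=\sup\Big\{\frac{\mu(L)}{(2r)^m}:0<r<\varepsilon,\ Z(L)\subset T(a,\varepsilon,r)\Big\},\qquad F=\inf_{\varepsilon>0}F_\varepsilon.$$
The $F_\varepsilon$ are nonnegative, symmetric, lower semicontinuous and increasing in $\varepsilon$. By Lemma 5.1 they are uniformly bounded for small $\varepsilon$. Comparing the sets $T$ gives
$$F_\varepsilon(a)\le F_{2\varepsilon}(\tilde a)\quad\text{if }|a-\tilde a|\le c\varepsilon. \tag{5.1}$$
Hence $F$ is upper semicontinuous.

### 5.2. The upper bound

Fix a body $K$, and regard $\sigma=\sigma_K$ as a measure on $\Sigma$. For closed $E\subset\Sigma$, let $\theta(E)$ be the supremum of $\limsup\mu(L_j)$ over all sequences of bodies $L_j\to K$ such that every limit point of the sets $Z(L_j)$ lies in $E$.

Such limit points lie in $N(K)$, so $\theta(E)$ depends only on $E\cap N(K)$. The function $\theta$ is monotone, with $\theta(\emptyset)=0$ and $\theta(\Sigma)=\mu(K)$. Moreover,
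$$\theta(E)\le Cr^m\quad\text{if }\operatorname{diam}(E\cap N(K))<r\le1, \tag{5.2}$$
and, for any motion $g$ and $r<\varepsilon$,
$$\theta(E)\le F_\varepsilon(a)(2r)^m\quad\text{if }E\cap N(K)\subset gT(a,\varepsilon,r). \tag{5.3}$$

A *box* is a set $X\times Y$, where $X$ is closed and convex and $Y$ is the intersection of $S^{n-1}$ with a closed convex cone. A *cut* divides a box $E$ into two boxes $E_1,E_2$, either by a hyperplane in $x$ or by a linear hyperplane in $u$. We claim
$$\theta(E)\le\theta(E_1)+\theta(E_2). \tag{5.4}$$

Let $L_j$ be admissible for $E$. For a cut in $x$, apply Lemma 4.1 to each $L_j$. Use the open $\delta_j$-neighbourhoods of the two parts of $X$ and of $Y$, where $\delta_j\to0$ slowly. This gives admissible sequences for $E_1$ and $E_2$.

For a cut in $u$, put the origin in $\operatorname{int}K$, and take a cube $W$ with $K\subset\operatorname{int}W$. Define $\nu(M)=\mu(M^\circ\cap W)$, where $M^\circ=\{h_M\le1\}$. This is a valuation on $\mathcal K^n$, because $h_{M\cup M'}=\max(h_M,h_{M'})$ and $h_{M\cap M'}=\min(h_M,h_{M'})$ when $M\cup M'$ is convex. It is nonnegative and vanishes on polytopes.

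Apply the preceding argument to $\nu$ and $L_j^\circ\to K^\circ$. Use the two cones as the convex sets, and $\{x/|x|:x\in X\cap\partial K\}$ as the set of normals. Taking polars again and using (F1) proves (5.4).

A *grid of mesh $\rho$* is obtained from a large cube times $S^{n-1}$ by the following cuts.

* Cut $x$ along coordinate hyperplanes spaced $\rho$ apart.
* Cut $u$ along the hyperplanes $u_i=\pm u_j$, $i\ne j$.
* Cut each resulting chamber on which $|u_j|$ is maximal along $u_i=k\rho u_j$, for $i\ne j$ and $k\in\mathbb Z$.

The cells have diameter $O(\rho)$, and a ball of radius $\rho$ meets boundedly many of them. After a generic small motion of the grid, the overlaps of cells are null for any given finite measure.

A ball of radius $\rho\le1$ centred on $N(K)$ has $\sigma$-measure at least $c\rho^m$. Cut a box $E$ by a grid and use (5.2) and (5.4). This bounds $\theta(E)$ by a constant times the measure of the $\rho$-neighbourhood of $E\cap N(K)$. Letting $\rho\to0$ gives
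$$\theta(E)\le C\sigma(E)\quad\text{for every box }E. \tag{5.5}$$

**Proposition 5.2.** *For every body $K$, $\mu(K)\le\Phi_F(K)$.*

*Proof.* By the theorems of Lusin and Egorov, there is a compact $G\subset N(K)$, with complement of arbitrarily small measure, on which $A_K$ is continuous and (3.1) holds uniformly. Fix $G$ and a small $\varepsilon>0$. Take a grid of small mesh $\rho$ with $\sigma$-null overlaps.

Let a cell $D$ meet $G$. Choose coordinates in which some point of $G\cap D$ is $(0,e_n)$ and has shape operator $A=\operatorname{diag}(a)$, with $a$ ordered. Define $\ell:D\to\mathbb R^m$ by
$$\ell_i(x,u)=\frac{x_i}{1-a_i}\quad\text{if }a_i\le\tfrac12,\qquad\ell_i(x,u)=\frac{u_i}{a_iu_n}\quad\text{if }a_i>\tfrac12.$$
Its derivative at $(0,e_n)$ sends $((I-A)w,Aw)$ to $w$.

Each $z\in G\cap D$ has a frame $g_z$ within $O(\rho)$ of the identity. For $\tilde z\in N(K)\cap D$, the point $g_z^{-1}\tilde z$ satisfies (3.1) with this fixed $A$, and
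$$\ell(\tilde z)-\ell(z)=w+o(|w|).$$
The relative errors here tend to zero uniformly as $\rho\to0$. For small $\rho$ we therefore have:

* if $\ell(\tilde z)-\ell(z)\in[-r,r]^m$, then $\tilde z\in g_zT(a,\varepsilon,r)$;
* $|\tilde z-z|\le C|\ell(\tilde z)-\ell(z)|$;
* the compact set $J=\ell(G\cap D)$ has volume $|J|\le(1+\varepsilon)\sigma(G\cap D)$.

Tile $\mathbb R^m$ by a lattice of cubes of side $2r$. Their preimages under $\ell$ are boxes obtained from $D$ by cuts. By averaging, we may translate the tiling so that the cubes with centre in $J$ have total volume at least $|J|$. As $r\to0$, all cubes meeting $J$ have total volume at most $|J|+o(1)$. So only $o(r^{-m})$ cubes meet $J$ without having their centre in it.

Use (5.3) for the cubes centred in $J$, (5.2) for the other cubes meeting $J$, and (5.5) for the rest. Letting $r\to0$ gives
$$\theta(D)\le(1+\varepsilon)F_\varepsilon(a)\,\sigma(G\cap D)+C\sigma(D\setminus G).$$
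For cells missing $G$, use (5.5). Sum over the cells. By (5.1) and continuity of $a_K$ on $G$, for small $\rho$ we get
$$\mu(K)\le(1+\varepsilon)\int F_{2\varepsilon}(a_K)\,d\sigma+C\sigma(N(K)\setminus G).$$
The constant $C$ is independent of $G$ and $\varepsilon$. Let $\varepsilon$ and $\sigma(N(K)\setminus G)$ tend to zero. ∎

### 5.3. The lower bound

Let $K$ be smooth and $z_*\in N(K)$. Put $b=a_K(z_*)\in(0,1)^m$. Choose a frame $g_0$ at $z_*$ in which $A_K(z_*)=H:=\operatorname{diag}(b)$. Parametrize $N(K)$ near $z_*$ as $z(t)$, where $t$ is the coordinate $w$ in this frame. Extend $g_0$ to a smooth family of frames $g_t$ at $z(t)$.

**Lemma 5.3.** *Let $a\in[0,1]^m$ and $s_i>\max\big(\frac{a_i}{b_i},\frac{1-a_i}{1-b_i}\big)$. Put $\Lambda_r=\prod_i2rs_i\mathbb Z$. There is $\varepsilon>0$ such that, for $r<\varepsilon$ and distinct $t,\tilde t\in\Lambda_r$ of length less than $\varepsilon$,*
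$$\langle y-x,u\rangle<0\quad\text{whenever }(x,u)\in g_tT(a,\varepsilon,r),\ (y,v)\in g_{\tilde t}T(a,\varepsilon,r).$$

*Proof.* Put $\tau=\tilde t-t$ and $d=|\tau|$. Since $s_i>1$, we have $d\ge2r$. The error terms below are uniform as $\varepsilon\to0$.

Work in the frame $g_t$, and write $g_t^{-1}g_{\tilde t}(p)=Rp+\xi$. Then $R=I+O(d)$, and (3.1) gives
$$\xi'=(I-H)\tau+o(d),\qquad\xi_n=-q_H(\tau)+o(d^2),\qquad R^{\mathsf T}e_n=e_n-H\tau+o(d).$$
Let $w,\tilde w\in[-r,r]^m$ be the parameters of the two points in the definition of $T$. Then
$$y'=(I-H)\tau+(I-A)\tilde w+o(d),$$
$$y_n=-q_H(\tau)-q_A(\tilde w)-\langle H\tau,(I-A)\tilde w\rangle+o(d^2).$$
Substitution gives $\langle y-x,u\rangle=-\sum_iD_i+o(d^2)$. With the index $i$ suppressed,
$$D=\tfrac12b(1-b)\tau^2+b(1-a)\tau\tilde w-a(1-b)\tau w+\tfrac12a(1-a)(\tilde w-w)^2.$$
If $\tau=0$, then $D\ge0$. If $\tau\ge2rs$, then
$$\partial_{\tilde w}D=(1-a)\big(b\tau+a(\tilde w-w)\big)\ge0,\qquad\partial_wD=-a\big((1-b)\tau+(1-a)(\tilde w-w)\big)\le0.$$
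So the minimum is attained at $\tilde w=-r$, $w=r$, and
$$D\ge\tfrac12(b\tau-2ar)\big((1-b)\tau-2(1-a)r\big)\ge c\tau^2.$$
The case $\tau\le-2rs$ is symmetric. Thus $\sum D_i\ge cd^2$, with $c>0$ depending only on $a,b,s$. ∎

For $b\in(0,1)^m$ define
$$\pi(a,b)=\prod_i\max\Big(\frac{a_i}{b_i},\frac{1-a_i}{1-b_i}\Big),\qquad\tilde F(b)=\sup_{a\in[0,1]^m}\frac{F(a)}{\pi(a,b)}.$$
Then $\tilde F$ is bounded and $\tilde F\ge F$. It is continuous on the open cube, since $\pi(a,b)\le\pi(a,b')\pi(b',b)$.

**Proposition 5.4.** *For smooth $K$, $\mu(K)\ge\int\tilde F(a_K)\,d\sigma_K$.*

*Proof.* Fix $\eta>0$. At each $z_*$, choose $a,s$ as in Lemma 5.3 with $F(a)/\prod s_i>\tilde F(b)-\eta$. The chart $z(t)$ has Jacobian $1$ at $0$. Shrink it so that Lemma 5.3 applies and every compact set $\Delta$ in its domain satisfies
$$|\Delta|\le2\sigma_K(z(\Delta)),\qquad\frac{F(a)\,|\Delta|}{\prod s_i}\ge\int_{z(\Delta)}\big(\tilde F(a_K)-2\eta\big)\,d\sigma_K.$$
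Cover $N(K)$, up to measure $\eta$, by finitely many disjoint compact patches $z(\Delta)$. Here each $\Delta$ is a finite union of cubes in one such chart.

For each patch, the definition of $F$ supplies arbitrarily small $r$ and a body $L$ with
$$Z(L)\subset T(a,\varepsilon,r),\qquad\mu(L)\ge(F(a)-\eta)(2r)^m.$$
Take the copies $g_tL$ for $t\in\Lambda_r\cap\Delta$. Their number is $(1+o(1))|\Delta|/((2r)^m\prod s_i)$.

Fix a convex body $K_0\subset\operatorname{int}K$. The hypothesis of Lemma 4.2 holds within each patch by Lemma 5.3. For small $r$ it holds between different patches by strict convexity of $K$, and it also holds for $y\in K_0$.

Letting $K_0\to K$ and all $r\to0$, we obtain bodies $M_j\to K$ with
$$\liminf\mu(M_j)\ge\int\tilde F(a_K)\,d\sigma_K-C\eta,$$
where $C$ depends only on $K$ and $\mu$. Upper semicontinuity finishes the proof. ∎

### 5.4. End of the proof of Theorem A

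Propositions 5.2 and 5.4, together with $F\le\tilde F$, give $\mu(K)=\Phi_F(K)$ for smooth $K$. They also give $F(a_K)=\tilde F(a_K)$ almost everywhere on $N(K)$. Since $F$ is upper semicontinuous and $\tilde F$ is continuous, this holds everywhere on $N(K)$.

Every point of $(0,1)^m$ occurs, up to order, on some ellipsoid. So $F=\tilde F$ on the open cube. In particular,
$$F(b)\ge F(a)/\pi(a,b)\qquad(a\in[0,1]^m,\ b\in(0,1)^m).$$
As $b\to a$ we have $\pi(a,b)\to1$. With upper semicontinuity, this gives $F(b)\to F(a)$. Since this holds at every $a$, the function $F$ is continuous on the closed cube.

For any body $K$, Lemma 3.1 now gives smooth $K_j\to K$ with
$$\mu(K)\ge\limsup\mu(K_j)=\lim\Phi_F(K_j)=\Phi_F(K).$$
By Proposition 5.2, equality holds.

If $\dim K<n$, choose $e$ not parallel to the affine hull of $K$. Then $K=(K+[0,e])\cap(K+[-e,0])$, and the union of these two sets is convex. Both $\mu$ and $\Phi_F$ are valuations, so they agree on $\mathcal K^n$ by downward induction on dimension.

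Adding back the intrinsic volumes gives $\mu=cV_n+\Phi_F$ with $F$ continuous. By Lemma 3.2, $F\in\mathcal Q$. ∎

## 6. The local theorem and consequences

*Proof of Theorem C.* Section 3 shows that $\Phi_F$ has the three properties for $F\in\mathcal Q$.

Conversely, let $\Gamma$ have them. By [HS, Lemma 3.3 and Theorem 2.2, with $p=0$], conditions 1 and 2 imply two things: $\Gamma(K,\cdot)$ is concentrated on $N(K)$, and on polytopes $\Gamma$ is a linear combination of the support measures. Subtract this combination. Then $\Gamma\ge0$ by condition 3, and $\Gamma$ is a valuation by (3.2). Section 5 applies to $\mu=\Gamma(\cdot,\Sigma)$ and gives $\mu=\Phi_F$ with $0\le F\in\mathcal Q$.

Let $\Psi$ be either $\Gamma$ or $\Phi_F(\cdot,\cdot)$. It vanishes on polytopes, so by condition 2 the measure $\Psi(L,\cdot)$ is concentrated on $Z(L)$ for every body $L$. Condition 3 then gives $\theta(E)\le\Psi(K,E)$ for every body $K$ and closed set $E$.

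Take a grid whose overlaps are null for both measures. Then
$$\mu(K)\le\sum_D\theta(D)\le\sum_D\Psi(K,D)=\mu(K).$$
Hence $\Gamma(K,D)=\theta(D)=\Phi_F(K,D)$ for every cell $D$. Letting the mesh tend to zero shows that the measures agree. Lower-dimensional $K$ are treated as in Section 5.4. ∎

**Corollary 6.1.** *Every upper semicontinuous invariant valuation is locally bounded and reflection invariant. It is determined by its values on smooth bodies, and it extends additively to finite unions of convex bodies.*

This follows from Theorem A, Lemma 3.1 and (3.2).

**Corollary 6.2.** *If such a valuation $\mu$ vanishes on polytopes and on lower-dimensional sets, then for all bodies $K$*
$$\mu(K)=\int_{\partial K}\zeta(k_1,\dots,k_m)\,d\mathcal H^m,\qquad\zeta(k)=F\Big(\frac{k_1}{1+k_1},\dots,\frac{k_m}{1+k_m}\Big)\prod_i(1+k_i).$$

*Proof.* Here $F\ge0$. Evaluating $\mu$ on $(n-1)$-dimensional ellipsoids shows that $F=0$ whenever some $a_i=1$. Apply the area formula to $x+u\mapsto x$, whose Jacobian is $\prod(1-a_i)$. ∎

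The earlier classifications follow quickly.

* **Hadwiger.** If $\mu$ is continuous, then $\pm F\in\mathcal Q$, so $F$ is multi-affine.
* **Ludwig.** For $n=2$, the class $\mathcal Q$ consists of the continuous concave functions on $[0,1]$. Subtracting an affine function and applying Corollary 6.2 gives [L1].
* **Ludwig–Reitzner.** If $\mu$ is $\mathrm{SL}(n)$ invariant, its polytopal part is $c_0V_0+c_1V_n$. The remainder vanishes on lower-dimensional sets, since $\mathrm{SL}(n)$ and translations shrink them to points. Apply Corollary 6.2 and compare small caps of $B$ with their $\mathrm{SL}(n)$ images. This gives $\zeta(k)=\zeta(1,\dots,1)(k_1\cdots k_m)^{1/(n+1)}$.
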